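\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The boundary of the Teichm\"uller--Hitchin component]{Parabolic Higgs
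bundles and the Thurston boundary of the Teichm\"uller--Hitchin component of a
punctured surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Teichm\"uller--Hitchin component for $\mathrm{PSL}_n\R$ of a punctured
Riemann surface has two global parametrizations: by meromorphic differentials,
through parabolic Higgs bundles, and by the positive coordinates of Fock and
Goncharov. We prove, for every $n$, that the transcendental change of
coordinates between them converges after rescaling, locally uniformly, to a
homeomorphism from the Hitchin base onto the space of higher laminations. No
assumption is made on the spectral curve. Hence Hitchin's parametrization
extends to a homeomorphism from a closed ball onto the Thurston
compactification, and the eigenvalues of the holonomy of every loop have
limiting exponents along every ray. For $n=2$ these are the punctured versions
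of theorems of Wolf and of Hubbard and Masur.
\end{abstract}

\maketitle

\section{Introduction}

Thurston compactified Teichm\"uller space to a closed ball by adding the sphere
of projective measured laminations. Two theorems tie this construction to
complex analysis on a fixed Riemann surface. Hubbard and Masur \cite{HM} proved
that quadratic differentials correspond homeomorphically to measured
laminations. Wolf \cite{Wolf} parametrized Teichm\"uller space by quadratic
differentials, using harmonic maps, and proved that this parametrization
extends to Thurston's boundary, where it becomes the map of Hubbard and Masur
(see \cite{Sakai} for surfaces with punctures).

The analytic half of this picture was carried to higher rank by Hitchin
\cite{Hit87,Hit92}, who used Higgs bundles to parametrize a component of the
space of representations in $\mathrm{PSL}_n\R$ by differentials
$(q_2,\dots,q_n)$. In the presence of punctures one needs parabolic Higgs
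bundles, and the correspondence of Simpson \cite{Sim90}, extended to real
groups by Biquard, Garc\'{\i}a-Prada and Mundet i Riera \cite{BGM}. The outcome
\cite{BAG}, \cite[Section 8.1]{BGM} is a Teichm\"uller--Hitchin component with
unipotent monodromy at the punctures, parametrized by a vector space $A$ of
meromorphic differentials.

Thurston's half was generalised by quite different means. Fock and Goncharov
\cite{FG} described the same representations by positive coordinates attached
to a triangulation. The logarithms of these coordinates fill a real vector
space $V$, and its sphere at infinity is a boundary independent of the
triangulation. The tropical points which make up this boundary are the higher
laminations; they were related to affine buildings by Le \cite{Le}.
A compactification by length functions was constructed by Parreau \cite{Par}.

The change of coordinates $\Phi:A\to V$ involves solving Hitchin's equations
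and integrating a flat connection. Its behaviour at infinity is the subject of
predictions of Gaiotto, Moore and Neitzke \cite{GMN} and of the WKB problem of
Katzarkov, Noll, Pandit and Simpson \cite{KNPS}; see also \cite{KS}. Parallel
transport along \emph{non-critical} paths is understood by work of Collier and
Li \cite{CL}, Mochizuki \cite{Moc}, and Sagman and Smillie \cite{SS}. A closed
loop is in general not of this kind. Growth rates for all closed loops were
found for $n=3$ and $q_2=0$, on compact surfaces, by Loftin, Tamburelli and
Wolf \cite{LTW} and by Reid \cite{Reid}.

Our purpose is to prove the theorems of Wolf and of Hubbard and Masur in every
rank, on every punctured surface. Write $t\cdot(q_k)=(t^kq_k)$. The main result
(Theorem \ref{main}) is that
\[
\sigma(a)=\lim_{t\to\infty}\frac1t\,\Phi(t\cdot a)
\]
\emph{exists for every $a\in A$, uniformly on compact sets, and defines a
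homeomorphism $\sigma:A\to V$.} The spectral curve of $a$ may be singular or
non-reduced. It follows that the radial compactification of $A$ is the
compactification of Fock and Goncharov. In particular it does not depend on the
complex structure, and the mapping class group acts on it.

The main difficulty is cancellation. The holonomy of a loop is a product of
matrices whose leading terms may be known, while the leading terms of the
product cancel. One may hope to exclude this for generic Higgs bundles, but the
Teichm\"uller--Hitchin component has measure zero in the complex moduli space,
and we want every one of its points. We do not multiply local solutions at all.
We show instead that the $L^2$ norm of the Higgs field is a plurisubharmonic
function of logarithmic growth on the character variety. It can then be
approximated by the canonical theta functions of cluster theory
\cite{GHKK,GS,Shen,CMMM}. These have positive coefficients, so they suffer no
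cancellation at positive points. The Monge--Amp\`ere equation satisfied by the
hyperk\"ahler metric transfers this information from the theta functions back
to the Higgs field.

A second feature is the proof that the limit is injective. It rests on an
exchange between two complex structures: a function which is plurisubharmonic
on the character variety has plurisubharmonic averages over the fibres of the
Hitchin map.

Several ingredients have antecedents. That a limiting valuation determines the
limiting spectral curve (Section \ref{s:norms}) is a form of the uniqueness of
harmonic maps to buildings \cite{GrS}, as envisaged in \cite{KNPS}. In rank two
it is due to Daskalopoulos, Dostoglou and Wentworth \cite{DDW}; see also
\cite{CH}, and \cite{HS} for its use in the geometric P=W conjecture. Our local
model is a variant of those of \cite{Moc,SS}. Section \ref{s:conv} uses
Demailly's approximation by Bergman spaces \cite{Dem}, and a domination
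argument modelled on the non-Archimedean one of \cite{BFJ}. Fibre integration
of quaternionic forms along Lagrangian fibrations appears in \cite{SV}.

The paper is arranged as follows. In Section \ref{s:comp} we introduce the two
parametrizations and state the theorem. Section \ref{s:moduli} collects the
results on moduli spaces and theta functions that we quote. In Section
\ref{s:norms} we construct a continuous map $\kappa:V\to A$, which will be the
inverse of $\sigma$. In Section \ref{s:conv} we prove that $\kappa$ governs the
asymptotics of the component, and in Section \ref{s:inj} that it is injective.
Section \ref{s:appl} gives applications. Three elementary analytic lemmas are
placed in an appendix.

Some questions remain. The coordinates and the theta functions require at least
one puncture, and compact surfaces are not covered. We obtain no rate of
convergence, and we do not prove the expression of $\sigma$ through periods
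predicted in \cite{GMN}.

\section{The Teichm\"uller--Hitchin component}\label{s:comp}

\subsection{Parabolic Higgs bundles}

Let $X$ be a compact Riemann surface of genus $\mathsf g$ with canonical bundle
$K$, and let $D$ be a reduced divisor of degree $r\geq1$, with
$2\mathsf g-2+r>0$. We give $X^*=X\setminus D$ its complete hyperbolic metric.
Let $G=\mathrm{PGL}_n\C$ and
\[
A=\bigoplus_{k=2}^nH^0\big(X,K^k((k-1)D)\big),\qquad d=\dim_\C A,\qquad N=2d.
\]
Fix a Hermitian norm $\|\cdot\|$ on $A$. For $a=(q_k)$ put
$t\cdot a=(t^kq_k)$ and $|a|=\sum\|q_k\|^{1/k}$, so that $|t\cdot a|=t|a|$ for
$t>0$.

We consider parabolic $G$-Higgs bundles with zero weights and regular nilpotent
residues. Homogeneous generators $p_2,\dots,p_n$ of the invariant polynomials
define the \textbf{Hitchin map} $h=(p_k(\varphi))$, with values in $A$. Choose
them as in \cite[Section 8.1]{BGM}. The Higgs bundles constructed there from
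the principal $\mathfrak{sl}_2$ form a section of $h$, and they are stable and
simple. The one over $a$ corresponds to an irreducible representation
\[
\rho_a:\pi_1(X^*)\to\mathrm{PSL}_n\R
\]
with regular unipotent monodromy at the punctures. These representations form
the \textbf{Teichm\"uller--Hitchin component}. The representation $\rho_0$ is
the Fuchsian uniformization followed by the principal embedding.

\subsection{Positive local systems}

We recall some facts from \cite{FG}. A framing of a $G$-local system on $X^*$
is a monodromy invariant full flag at each puncture. Let $\cX$ be the moduli
stack of framed local systems. Fix an ideal triangulation without self-folded
triangles. Its cross ratios and triple ratios identify an open part of $\cX$
with an algebraic torus $\cT$. The ratios of eigenvalues at the punctures are
characters of $\cT$. Let $T$ be the identity component of their common kernel;
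it has dimension $N$. Let $V$ be the Lie algebra of $T(\R_{>0})$, with a
Euclidean norm $|\cdot|$, so that $T=\exp(V\oplus iV)$.

A local system with regular unipotent monodromy has a unique framing. It is
\textbf{positive} if its coordinates are defined and positive, and their
logarithms then give a point of $V$. The representation $\rho_0$ is positive.

\subsection{The correspondence at infinity}

\begin{theorem}\label{main}
\begin{enumerate}
\item Every $\rho_a$ is positive, and its logarithmic coordinates define a
homeomorphism $\Phi:A\to V$.
\item There is a homeomorphism $\sigma:A\to V$, with
$\sigma(t\cdot a)=t\sigma(a)$ for $t>0$, such that
\[
t^{-1}\Phi(t\cdot a)\longrightarrow\sigma(a)\qquad(t\to\infty)
\]
uniformly on compact subsets of $A$.
\end{enumerate}
\end{theorem}

Part (1) is essentially known, see \cite{BAG,CZZ}. We include it because it
costs only a few lines.

\subsection{Reduction to large genus}\label{ss:reduction}

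Choose a finite unramified cover of $X^*$ with genus at least two and at least
two punctures, and lift the triangulation. The logarithmic canonical bundle,
the section of $h$ and the harmonic metrics all pull back. So $A$ and $V$ embed
linearly in the corresponding spaces $A'$ and $V'$ of the cover. If the theorem
holds for the cover, then $\rho_a$ is positive, $\Phi'$ restricts to $\Phi$,
and $\sigma'$ restricts to a map $\sigma:A\to V$. Both restrictions are
continuous, injective and proper. By invariance of domain they are
homeomorphisms.

We therefore assume, until the end of Section \ref{s:inj}, that
$\mathsf g\geq2$ and $r\geq2$. The letters $c,C$ denote positive constants
which may change from line to line.

\section{Moduli spaces}\label{s:moduli}

\subsection{The hyperk\"ahler structure}

Let $\cM$ be the connected component, containing the section, of the moduli
space of stable and simple Higgs bundles of the above type. We use the
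following from \cite{Sim90}, \cite{Biq} and \cite[Proposition 7.1 and Theorem
7.8]{BGM}. The space $\cM$ is a hyperk\"ahler manifold $(g,I,J,\mathsf K)$ of
complex dimension $N$. A tangent vector is an $L^2$ harmonic deformation
$(\dot\nabla,\dot\varphi)$ of a solution of Hitchin's equations, and $g$ is the
$L^2$ metric. For $I$, the space $\cM$ is a quasi-projective variety of Higgs
bundles. For $J$, it is a component of the variety of irreducible
representations with trivial centralizer and regular unipotent monodromy, and
the holomorphic symplectic form is a multiple of Goldman's.

Let $S_t$ be the map which multiplies the Higgs field by $t$. The form
$\Omega=\omega_J+i\omega_{\mathsf K}$ satisfies $S_t^*\Omega=t\Omega$. The
Higgs field is square integrable (see Lemma \ref{first}). Let $\|\varphi\|$ be
the $L^2$ norm of the pair $(0,\varphi)$, and let $\psi=\frac12\|\varphi\|^2$
be the \textbf{energy}. As in \cite{Hit87}, the gradient of $\psi$ is the
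harmonic projection of $(0,\varphi)$. This vector field generates the flow
$S_{e^s}$, and $|\nabla\psi|\leq\|\varphi\|$.

For each of the complex structures put $d^c\psi=-d\psi\circ I$, and so on. The
Lie derivative of the K\"ahler form along $\nabla\psi$ is then $dd^c\psi$. Hence
\begin{equation}\label{potentials}
dd^c_J\psi=\omega_J,\qquad
S_t^*\omega_I=\omega_I+dd^c_I\int_1^t\psi\circ S_s\,\frac{ds}s .
\end{equation}
The Riemannian measure $\mu$ is a multiple of $|\Omega^d|^2$, so
$S_t^*\mu=t^N\mu$.

\begin{lemma}\label{sqrt}
The function $\|\varphi\|$ is plurisubharmonic for $J$.
\end{lemma}

\begin{proof}
Write $p=\|\varphi\|>0$. Since $|\nabla p|\leq1$, \eqref{potentials} gives
\[
p\,\big(\Hess p(v,v)+\Hess p(Jv,Jv)\big)=|v|^2-dp(v)^2-dp(Jv)^2\geq0.\qedhere
\]
\end{proof}

Let $A^\circ\subset A$ be the dense Zariski open set where the spectral curve
$\Sigma$ in the total space of $K(D)$ is smooth, and let
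$\cM^\circ=h^{-1}(A^\circ)$. The curve $\Sigma$ is totally ramified over $D$.
By \cite{BNR}, $h:\cM^\circ\to A^\circ$ is a proper submersion whose fibres are
connected components of $\mathrm{Pic}(\Sigma)/\mathrm{Pic}(X)$. The fibres are
Lagrangian, because $\Omega$ is exact and they are compact K\"ahler. The
complement of $\cM^\circ$ has measure zero.

\subsection{The character variety and theta functions}

Let $\Loc=\Hom(\pi_1(X^*),G)/\!\!/G$, and let $M$ be the normalization of the
closure of $(\cM,J)$ in $\Loc$. It is an irreducible affine variety containing
$\cM$ as a Zariski open set. Fix a closed embedding of $M$ in an affine space,
and put $\ell(x)=\log(e+|x|)$. Fix also a resolution $M'\to M$ which is an
isomorphism over $\cM$.

Forgetting the framing gives a birational morphism $T\to M$. We write
$x(\zeta)$ for the image of $\exp\zeta$, where $\zeta\in V\oplus iV$. Let
$T_0\subset T$ be the complement of a hypersurface, chosen so that $T_0$ embeds
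in $\cM$. The Goldman and Fock--Goncharov Poisson structures agree (see
\cite{Sun}), so Goldman's form is invariant on $T$. Thus \emph{$\mu$ is a Haar
measure on $T$}.

For a nonzero Laurent polynomial $f=\sum c_mz^m$ on $T$ we put
\[
\trop f(w)=\max\{\langle m,w\rangle: c_m\neq0\},\qquad w\in V,
\]
and similarly on $\cT$. This applies in particular to $f\in\cO(M)$. If the
coefficients are nonnegative, then
\begin{equation}\label{nocancel}
\log f(\exp w)=\trop f(w)+O(1)\qquad(w\in V).
\end{equation}

The input from cluster theory is the following.

\begin{theorem}[\cite{GHKK,GS,Shen,CMMM}]\label{theta}
The ring $\cO(\cX)$ has a basis $\Theta$ over $\C$ with these properties.
\begin{enumerate}
\item Each $\vartheta\in\Theta$ is a Laurent polynomial on $\cT$ with
nonnegative coefficients.
\item $\Theta$ is stable under multiplication by the characters of $\cT$ which
are trivial on $T$.
\item If $\vartheta_1,\dots,\vartheta_k\in\Theta$ are distinct and all
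$c_i\neq0$, then $\trop\sum c_i\vartheta_i=\max_i\trop\vartheta_i$ on $\cT$.
\end{enumerate}
\end{theorem}

The theta functions and their positivity come from \cite{GHKK}. Property (2) is
part of their construction, since the characters in question are Casimirs. They
form a basis of the cluster Poisson algebra by \cite{GHKK,GS}; this is where we
need $r\geq2$. That algebra is $\cO(\cX)$ by \cite{Shen}. Property (3) is the
valuative independence theorem of \cite{CMMM}.

\begin{lemma}\label{leaf}
The restriction to $T$ of each $\vartheta\in\Theta$ belongs to $\cO(M)$. If $f$
is a nonzero element of the image of $\cO(\Loc)$ in $\cO(M)$, there are
finitely many $\vartheta_i\in\Theta$ with $\trop f=\max_i\trop\vartheta_i$ on
$V$.
\end{lemma}

\begin{proof}
The variety of framed representations is proper over $\Hom(\pi_1(X^*),G)$. So
$\vartheta$ is integral over the functions on the latter, and, by averaging the
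equation over $G$, over $\cO(\Loc)$. This proves the first claim.

By (2) we can write $f=\sum c_i\vartheta_i|_T$ with $c_i\neq0$ and with the
$\vartheta_i$ in distinct orbits of the group $\Lambda$ of characters trivial on
$T$. Take $w\in V$ on which no nontrivial character of $T$ vanishes. The
$w$-leading part of $\vartheta_i$ on $\cT$ is $z^{m_i}P_i$, where
$P_i\in\C[\Lambda]$ has nonnegative coefficients. Suppose that $m_i$ and $m_j$
agree on $T$ for some $i\neq j$. We can then arrange $m_i=m_j$, and the leading
terms of $P_j\vartheta_i-P_i\vartheta_j$ cancel, contrary to (2) and (3). So the
leading monomials of the $\vartheta_i|_T$ are distinct. This proves the formula
at $w$, and such $w$ are dense.
\end{proof}

\subsection{First estimates}

On $\cM$ put $R=|h|$ and $h_t=t^{-1}\cdot h$. If $\lambda_1,\dots,\lambda_n$
are the eigenvalue one-forms defined by $a$, let
\[
e(a)=\Big(c_0\int_{X^*}\sum|\lambda_i|^2\Big)^{1/2},
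\]
where $c_0$ is such that $e=\|\varphi\|$ for a pointwise normal Higgs field.
The function $e$ is continuous and comparable to $|a|$.

\begin{lemma}\label{first}
On $\cM$ one has
\[
\sup_{X^*}|\varphi|\leq C(1+R),\qquad cR\leq\|\varphi\|\leq C(1+R),\qquad
\ell\leq C(1+R).
\]
For each $b>0$ and all $t\geq1$, one has $|dh_t|_g\leq C_b/t$ on
$\{R\leq bt\}$.
\end{lemma}

\begin{proof}
For a harmonic bundle on a disc with eigenvalues bounded by $L$, the Higgs
field is bounded by $C(1+L)$ on a smaller disc (Simpson's estimate
\cite{Sim90}, see \cite[Proposition 2.1]{Moc}). The differentials in $A$ are
bounded for the hyperbolic metric. Applying the estimate on unit balls of the
universal cover gives the first inequality. The second follows because the area
is finite and $\|\varphi\|\geq e\circ h$. The holonomy along a fixed path has
norm at most $e^{C(1+R)}$, which gives the third. Finally, the variation of
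$p_k(\varphi)$ is bounded pointwise by $C|\varphi|^{k-1}|\dot\varphi|$, and the
$L^2$ norm on a fixed disc is a norm on $A$.
\end{proof}

\section{Harmonic norms on local systems}\label{s:norms}

\subsection{Definition and uniqueness}

Let $L$ be a field with a non-Archimedean absolute value, and let $\cV$ be a
local system of finite-dimensional $L$-vector spaces on $X^*$.

\begin{definition}
A \textbf{harmonic norm} on $\cV$ is a family of norms $|\cdot|_z$ on the
fibres, for $z$ outside a finite set $Z\supset D$, with the following property.
Near each point of $X\setminus Z$ there are a flat frame $(e_i)$ and real
harmonic functions $u_i$ such that
\begin{equation}\label{frame}
\Big|\sum c_ie_i\Big|_z=\max_i|c_i|e^{u_i(z)},\qquad
|du_i|\leq C\dist(\cdot,Z)^{\eps-1}.
\end{equation}
Here $C,\eps>0$ are independent of the point, and we use a smooth metric on
$X$.
\end{definition}

Harmonic norms induce harmonic norms on duals, tensor products and exterior
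powers, and after extension of the field $L$.

\begin{lemma}\label{unique}
Let $\cV$ and $\cV'$ carry harmonic norms and have isomorphic
semisimplifications. Near any $z_0\notin Z\cup Z'$, the families $(du_i)$ and
$(du_i')$ coincide up to order.
\end{lemma}

\begin{proof}
We may assume $Z=Z'$.

\emph{Lines.} Let $s$ be a local flat generator of a rank one subsystem. Then
$\log|s|$ is locally a maximum of harmonic functions. Its differential is
defined on all of $X\setminus Z$ and is $O(\dist(\cdot,Z)^{\eps-1})$. By
Stokes' formula the positive measure $dd^c\log|s|$ has total mass zero. So
$\log|s|$ is harmonic. By the maximum principle, a term of \eqref{frame} which
realizes $|s|$ at $z_0$ realizes it on a neighbourhood of $z_0$.

\emph{Subsystems.} Let $\mathcal W\subset\cV$ be a subsystem. Apply the above
to $\det\mathcal W$, and let $I$ be the multi-index of a dominant term. Then
$\mathcal W$ has a basis $\tilde e_i=e_i+\sum_{j\notin I}c_{ij}e_j$, $i\in I$.
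The $c_{ij}$ are ratios of Pl\"ucker coordinates, so $|c_{ij}e_j|_z\leq|e_i|_z$
near $z_0$. Hence \eqref{frame} still holds with $\tilde e_i$ in place of
$e_i$. The restricted and quotient norms on $\mathcal W$ and $\cV/\mathcal W$
are therefore harmonic, with functions $(u_i)_{i\in I}$ and
$(u_i)_{i\notin I}$. Passing to composition factors, we may assume $\cV=\cV'$.

\emph{Comparison.} Write $e_j=\sum\gamma_{ij}e_i'$. Regard the $k$-th exterior
power of the identity as a flat section of $\Hom(\Lambda^k\cV,\Lambda^k\cV')$.
The logarithm of its norm is
\[
\max_{|I|=|I'|=k}\Big(\log|\det\gamma_{I'I}|+\sum_{i\in I'}u_i'
-\sum_{j\in I}u_j\Big).
\]
This function is single valued, harmonic by the first step, and bounded by the
estimate on its differential. So it is constant. At $z_0$ the maxima for
$k=1,2,\dots$ are attained along increasing chains of index sets $I_k$ and
$I_k'$. To see this, perform Gaussian elimination, always choosing a pivot
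which maximizes $|\gamma_{ij}|e^{u_i'-u_j}$: the row and column operations are
then isometries. The corresponding terms are constant near $z_0$. Their
successive differences pair each $u_j$ with a different $u_i'$, in such a way
that $u_i'-u_j$ is constant.
\end{proof}

\subsection{The local model}

Consider a net of pairs $(x,t)$ with $x\in\cM$, $t\to\infty$ and
$h_t(x)\to a$. Fix a linear representation of $G$. Each $x$ gives a harmonic
vector bundle, with flat connection $\nabla+\varphi+\varphi^*$. The point $a$
gives eigenvalue one-forms in this representation. Let $Z$ be the finite set
consisting of $D$ and the points where the number of distinct eigenvalues
drops.

\begin{lemma}\label{local}
\begin{enumerate}
\item $\|\varphi\|/t\to e(a)$.
\item On a fixed neighbourhood of any $z_0\notin Z$ there are flat frames
$(e_i)$, depending on $(x,t)$, such that uniformly in $z$ and in $c_i\in\C$,
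\[
\Big|\sum c_ie_i(z)\Big|=e^{o(t)}\max_i|c_i|e^{tu_i(z)}.
\]
The $u_i$ are harmonic, and the $-\partial u_i$ are the eigenvalues given by
$a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=tB\,dz$, so that $B$ is locally bounded. We claim that
$t^{-1}\nabla B$ and $[B,B^*]$ tend to zero, locally uniformly on $X^*$.
Magnify the coordinate by $t$ around arbitrary points of a compact set. This
gives solutions of Hitchin's equations on larger and larger discs, with bounded
Higgs field and curvature. By Uhlenbeck compactness and elliptic regularity
they subconverge smoothly to a solution on $\C$ with $B$ bounded. It satisfies
\[
\partial_z\partial_{\bar z}|B|^2=|\nabla_zB|^2+|[B,B^*]|^2 .
\]
A bounded subharmonic function on $\C$ is constant, which proves the claim.
Thus $B$ is asymptotically normal, and (1) follows from the uniform bound of
Lemma \ref{first} and the finiteness of the area.

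Near $z_0$ let $\lambda_j\,dz$, $1\leq j\leq p$, be the distinct eigenvalues,
with multiplicities $n_j$. Define $u_j$ by $du_j=-2\,\mathrm{Re}(\lambda_jdz)$
and $u_j(z_0)=0$. After shrinking and relabelling, there is an open sector of
unit directions $v$ on which $du_1(v)>\dots>du_p(v)$, with gaps bounded below.
Let $P_j$ be the spectral projector of $B$ for the eigenvalues near
$\lambda_j$, given by a contour integral. By the claim,
\[
P_j-P_j^*,\qquad B-\sum\lambda_jP_j,\qquad t^{-1}\nabla P_j
\]
are $O(\eps)$, for some positive $\eps\to0$. For a flat section $s$, the
functions $Q_j=|P_js|^2$ therefore satisfy
\begin{equation}\label{ode}
dQ_j=2tQ_j\,du_j+O(\eps t)|s|^2 .
\end{equation}
It follows that the inequality $\sum_{i>j}Q_i\leq\sqrt\eps\sum_{i\leq j}Q_i$ is
preserved on moving in a direction of the sector. Indeed, when equality holds,
the derivative of the difference is at most $(-c\sqrt\eps+C\eps)t|s|^2$. In the
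same way $\sum_{i<j}Q_i\leq\sqrt\eps\sum_{i\geq j}Q_i$ is preserved in the
opposite directions.

Fix $z_\pm=z_0\pm\delta v$ with $v$ in the sector. Let $W_j$ be the space of
flat sections lying in $\bigoplus_{i\leq j}\im P_i$ at $z_-$ and in
$\bigoplus_{i\geq j}\im P_i$ at $z_+$. Then $\dim W_j\geq n_j$. On a fixed
neighbourhood of $z_0$ the sections in $W_j$ satisfy both inequalities, so
$|s-P_js|=o(|s|)$. Hence $\dim W_j=n_j$, and the $W_j$ are asymptotically
orthogonal. By \eqref{ode}, $|s(z)|=|s(z_0)|e^{tu_j(z)+o(t)}$ for $s\in W_j$.
Bases of the $W_j$ which are orthonormal at $z_0$ give (2).
\end{proof}

\subsection{From valuations to spectral curves}

We say that a net $(x,t)$, with $x\in\cM$ and $t\to\infty$, \textbf{converges
to} a function $\xi:\cO(M)\to[0,\infty)$ if $|f(x)|^{1/t}\to\xi(f)$ for all
$f$. Such a $\xi$ is a multiplicative non-Archimedean seminorm. The set $\cL$
of all these limits is closed under pointwise convergence.

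\begin{proposition}\label{kappa}
One has $R\leq C\ell$ on $\cM$. There is a continuous map $\kappa:\cL\to A$
such that $h_t(x)\to\kappa(\xi)$ whenever $(x,t)\to\xi$.
\end{proposition}

\begin{proof}
Take an ultranet $(x,t)$ with $R(x)=O(t)$. Then $h_t(x)$ has a limit $a$, and
$(x,t)$ has a limit $\xi$. Consider families of complex numbers $c$, indexed by
the net, with $|c|\leq e^{O(t)}$, and divide by those with $|c|^{1/t}\to0$. The
quotient is a field $L$ with non-Archimedean absolute value $\lim|c|^{1/t}$.
Evaluation gives a homomorphism $\cO(M)\to L$ which induces $\xi$.

For each representation of $G$, the same construction applied to flat sections
gives an $L$-local system $\cV$, because parallel transport along a fixed path
is $e^{O(t)}$. By Lemma \ref{local}, $|s|_z=\lim|s(z)|^{1/t}$ is a harmonic
norm whose forms $-\partial u_i$ are the eigenvalues given by $a$. The bound in
\eqref{frame} holds with $\eps=1/n$, since $q_k$ has poles of order less than
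$k$.

Suppose two ultranets have the same limit $\xi$. Their fields embed
isometrically in a common valued field, compatibly with the maps from $\cO(M)$.
The two local systems then have the same character, and so the same
semisimplification. By Lemma \ref{unique}, the two limits $a$ and $a'$ have the
same eigenvalues in every representation of $G$. Traces of powers in these
representations span the invariant polynomials, so $a=a'$.

Suppose next that $R/\ell$ is unbounded. Take an ultranet with $t=R(x)$ and
$\ell(x)=o(t)$. Then $|a|=1$ and $\xi\leq1$. Use the adjoint representation,
and enlarge $L$ to be algebraically closed and spherically complete. All
eigenvalues of the monodromy of $\cV$ have absolute value at most $1$. By
Burnside's theorem and the nondegeneracy of the trace form, each composition
factor has bounded monodromy. It therefore preserves a norm, which has an
orthogonal basis by spherical completeness. This is a harmonic norm with
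constant $u_i$. Lemma \ref{unique} gives $a=0$, a contradiction.

So every convergent net has $R=O(t)$, and all its ultra-subnets give the same
$a$. This defines $\kappa$. A map defined in this way by limits of nets, with
values in a metric space, is continuous.
\end{proof}

In particular $\psi$ is locally bounded on $M$. It extends to a locally bounded
plurisubharmonic function on $M'$, and also on $T$. On $M'$ the
Monge--Amp\`ere measure $(dd^c\psi)^N$ of \cite{BT} is a multiple of $\mu$. So
$\mu\{\ell\leq b\}$ and $\mu\{R\leq b\}$ are finite for all $b$.

\subsection{Tropical points}

For $w\in V$ define $\xi_w(f)=\exp\trop f(w)$, with $\xi_w(0)=0$. Call $w$
\textbf{generic} if no nontrivial character of $T$ vanishes on it. Each nonzero
Laurent polynomial then has a single leading monomial. Hence, uniformly for
$\zeta$ with bounded real part, $x(tw+\zeta)$ lies in $T_0$ for large $t$, and
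$(x(tw+\zeta),t)\to\xi_w$. By density, $\xi_w\in\cL$ for every $w$. We put
\[
\kappa(w)=\kappa(\xi_w),\qquad E(w)=e(\kappa(w)).
\]
These are continuous, and $\kappa(sw)=s\cdot\kappa(w)$ for $s>0$. For generic
$w$, with the same uniformity,
\begin{equation}\label{generic}
h_t\big(x(tw+\zeta)\big)\to\kappa(w),\qquad
t^{-1}\|\varphi\|\big(x(tw+\zeta)\big)\to E(w).
\end{equation}

Let $f_j$ be nonzero generators of the image of $\cO(\Loc)$ in $\cO(M)$.
Suppose that $w\neq0$ and all $\trop f_j(w)\leq0$. Then the $f_j$ are bounded
on the part of $T$ lying over a half-infinite tube in the direction $w$. That
set has infinite Haar measure, which contradicts $\mu\{\ell\leq b\}<\infty$.
Together with Lemma \ref{first}, this gives
\begin{equation}\label{proper}
\max_j\trop f_j(w)\geq c|w|,\qquad c|w|\leq E(w)\leq C|w|.
\end{equation}
By Lemma \ref{leaf} and \eqref{nocancel} we deduce
\begin{equation}\label{posproper}
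c|w|-C\leq\ell(x(w))\leq C(1+|w|)\qquad(w\in V).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(1)]
The set of $a$ for which $\rho_a$ is positive contains $0$. It is open, because
the coordinates of $\rho_a$ are real and continuous where defined. To see that
it is closed, let $a_k\to a$ with $\rho_{a_k}$ positive. By \eqref{posproper}
the points $\Phi(a_k)$ subconverge to some $w$. Then $x(w)$ is the class of the
irreducible representation $\rho_a$, which is therefore positive. So $\Phi$ is
defined on $A$. It is continuous and injective, and it is proper by
\eqref{posproper} and Proposition \ref{kappa}. Invariance of domain shows that
it is a homeomorphism.
\end{proof}

\section{Convergence on the positive locus}\label{s:conv}

The limit \eqref{generic} says nothing about sequences of positive points which
approach a non-generic direction. Their limit in $\cL$ need not be of the form
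$\xi_w$. In this section we prove that their spectral curves nevertheless
converge to $\kappa(w)$. The complex structure is $J$ throughout.

\subsection{Approximation by theta functions}

\begin{proposition}\label{approx}
There is a constant $C$ with the following property. For every integer $m\geq1$
there is a finite set $\Theta_m\subset\Theta$ such that on $V$
\[
(m-C)E\leq\max_{\vartheta\in\Theta_m}\trop\vartheta\leq(m+C)E .
\]
\end{proposition}

\begin{proof}
Coordinates $z_1,\dots,z_N$ on $T$ make $T_0$ a pseudoconvex domain in $\C^N$.
Let $\cH_m$ be the Hilbert space of holomorphic functions $F$ on $T_0$ with
\[
\|F\|_m^2=\int_{T_0}|F|^2e^{-2m\|\varphi\|}(1+|z|^2)^{-N-2}\,d\Leb<\infty .
\]
Write $z_i=g_i/g_0$ with $g_i\in\cO(M)$. For $F\in\cH_m$, the form
$g_0^{N+2}F\,dz_1\wedge\dots\wedge dz_N$ is square integrable against
$e^{-C_m\ell}$. It therefore extends holomorphically to $M'$, with poles of
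bounded order on a smooth projective compactification. So $\cH_m$ is finite
dimensional, and these forms lie in the finitely generated $\cO(\Loc)$-module
of algebraic top forms on $M'$. Clearing denominators, we find a nonzero
$f_0\in\cO(M)$, \emph{independent of $m$}, such that $f_0\cH_m$ lies in the
image of $\cO(\Loc)$.

Let $(F_j)$ be an orthonormal basis of $\cH_m$, and let $w$ be generic.
Integrate $|F_j|^2$ over the unit neighbourhood of $tw$ in logarithmic
coordinates and let $t\to\infty$. By \eqref{generic},
\[
\trop(f_0F_j)(w)\leq mE(w)+C|w|,
\]
with $C$ independent of $m$ and $w$.

For the opposite bound let $z^t=\exp(tw)$. Let $\chi$ be a standard cut-off
function, equal to $1$ near $z^t$, on the ball of radius
$\frac12\min_i|z_i^t|$. For large $t$ this ball lies in $T_0$, and
$\|\varphi\|=tE(w)+o(t)$ on it. The weight
$\phi=2m\|\varphi\|+2N\log|z-z^t|$ is plurisubharmonic by Lemma \ref{sqrt}.
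H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} gives $v$ with
$\bar\partial v=\bar\partial\chi$ and
\[
\int|v|^2e^{-\phi}(1+|z|^2)^{-2}\leq\int|\bar\partial\chi|^2e^{-\phi}.
\]
Then $F=\chi-v$ is holomorphic, $F(z^t)=1$, and
\[
\log\|F\|_m\leq-mtE(w)+Ct|w|+o(t).
\]
Since $\sum_j|F_j(z^t)|^2\geq\|F\|_m^{-2}$, we obtain
\[
\max_j\trop(f_0F_j)(w)\geq mE(w)-C|w|.
\]
Both inequalities extend to all $w$ by continuity. We conclude by
\eqref{proper} and Lemma \ref{leaf}.
\end{proof}

\subsection{The domination principle}

The measure $(dd^c\psi)^N$ is spread over the generic tropical directions. For
this reason an inequality which holds in those directions holds everywhere.

\begin{proposition}\label{domination}
Let $f\in\cO(M)$ be nonzero, with $\trop f\leq mE$ on $V$ for some $m>0$. For
every sequence $(x,t)$ with $x\in\cM$, $t\to\infty$ and $h_t(x)\to a$, one has
\[
\limsup\,t^{-1}\log|f(x)|\leq m\,e(a).
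\]
\end{proposition}

\begin{proof}
Suppose instead that $t^{-1}\log|f(x)|\to\beta>m'e(a)$ along a subsequence,
where $m'>m$. Choose $b>0$ with $\beta/m'>e(a)^2/(2b)+b/2$. Consider the
plurisubharmonic functions on $M'$
\[
P_t=\frac{\psi}{bt^2}+\frac b2,\qquad Q_t=\frac{\log^+|f|}{m't}.
\]
Since $E^2/(2b)+b/2\geq\max(E,b/2)$, we can fix $\eps_0>0$ so small that, by
\eqref{generic} and \eqref{proper}, the set
\[
U_t=\{P_t<Q_t+\eps_0(1+\ell/t)\}
\]
misses the compact torus $x(tw+iV)$ for each generic $w$ and all large $t$.

We claim that $\mu(U_t)=o(t^N)$. As $\psi\geq c\ell^2-C$, we have
$U_t\subset\{\ell\leq Ct\}$. Fix a large constant $B$. For $|w|\geq Bt$, Lemma
\ref{small}(1) and \eqref{proper} show that $\{\ell\leq Ct\}$ occupies a
proportion at most $Ce^{-c|w|}$ of the torus $x(w+iV)$. So this region
contributes $o(1)$. The region $|w|\leq Bt$ contributes $o(t^N)$ by dominated
convergence. This proves the claim.

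Choose $\eps_t\to0$ so slowly that $\mu(U_t)=o(\eps_t^Nt^N)$, and put
$s_t=\eps_t^{-1/2}$. Using the affine embedding of $M$, define
\[
v_t(y)=\max\big(t^{-1}\log|y-x|,\,-s_t\big),\qquad
B_t=\{y:|y-x|\leq e^{-s_tt}\}.
\]
The Lelong number of $M$ at $x$ is $1$, so $(dd^cv_t)^N$ gives mass at least
$ct^{-N}$ to $B_t$. This measure does not charge $M'\setminus\cM$.

Since $s_t\to\infty$, points of $B_t\cap\cM$ have the same limits in $\cL$ as
$x$. By Proposition \ref{kappa} and Lemma \ref{local}(1), we have uniformly on
$B_t\cap\cM$
\[
P_t\to\frac{e(a)^2}{2b}+\frac b2,\qquad Q_t+\eps_tv_t\to\frac\beta{m'} .
\]
Also $v_t\leq C(1+\ell/t)$ everywhere. So for large $t$ the set
$W_t=\{P_t<Q_t+\eps_tv_t\}$ contains $B_t\cap\cM$ and lies in the relatively
compact set $U_t$. The comparison principle \cite{BT} gives
\[
c\,\eps_t^Nt^{-N}\leq\int_{W_t}\big(dd^c(Q_t+\eps_tv_t)\big)^N
\leq\int_{W_t}(dd^cP_t)^N\leq Ct^{-2N}\mu(U_t).
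\]
This contradicts the choice of $\eps_t$.
\end{proof}

\subsection{From the energy to the spectral curve}

Let $y(s+i\alpha)$ be a holomorphic map from a plane domain to $M$ which meets
$\cM$ and satisfies $\ell\leq bt$. It leaves $\cM$ only on a discrete set, and
$\psi\circ y$ extends subharmonically. By \eqref{potentials}, Lemma \ref{first}
and Proposition \ref{kappa}, we have in the sense of distributions
\begin{equation}\label{area}
t^{-2}(\partial_s^2+\partial_\alpha^2)(\psi\circ y)
\geq t^{-2}|\partial_sy|_g^2\geq c_b\,\|\partial_s(h_t\circ y)\|^2 .
\end{equation}

\begin{theorem}\label{convergence}
If $w_k\to w$ in $V$ and $t_k\to\infty$, then
$h_{t_k}(x(t_kw_k))\to\kappa(w)$.
\end{theorem}

\begin{proof}
The points $x_k=x(t_kw_k)$ lie in $\cM$ by Theorem \ref{main}(1). The sequence
$h_{t_k}(x_k)$ is bounded, so we may suppose that it has a limit $a$. For
$\vartheta\in\Theta_m$, \eqref{nocancel} gives
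$t_k^{-1}\log\vartheta(x_k)\to\trop\vartheta(w)$. Propositions \ref{approx} and
\ref{domination} then give $(m-C)E(w)\leq(m+C)e(a)$. Letting $m\to\infty$,
\begin{equation}\label{noloss}
e(a)\geq E(w).
\end{equation}

Write $t=t_k$, and let $\langle\cdot\rangle$ denote the mean over $v$ in the
unit sphere of $V\oplus iV$. For $s\geq0$ put
\[
y(s,v)=x(tw_k+e^{-st}v),\qquad\Psi_k(s)=t^{-2}\langle\psi(y(s,v))\rangle .
\]
By Lemma \ref{small}(2) and Proposition \ref{kappa},
\begin{equation}\label{inprob}
h_t(y(s_k,\cdot))\to\kappa(w)\ \text{ in measure on the sphere, whenever }
s_k\to0 .
\end{equation}
Hence $\Psi_k(0)\to\frac12E(w)^2$, by Lemma \ref{local}(1) and boundedness.

As $\psi$ is plurisubharmonic, $\Psi_k$ is convex and nonincreasing. It is
bounded below by $t^{-2}\psi(x_k)$, which tends to $\frac12e(a)^2$. By
\eqref{noloss}, the total variation of $\Psi_k$ on $[0,\infty)$ is at most some
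positive $\delta_k\to0$. Put $s'=\delta_k^{1/3}$ and $s''=\delta_k^{-1/3}$.
Averaging \eqref{area} over the complex discs through $tw_k$ gives
$\Psi_k''\geq c\langle\|\partial_sh_t(y)\|^2\rangle$. By the Cauchy--Schwarz
inequality and convexity,
\[
\big\langle\|h_t(y(s',v))-h_t(y(s'',v))\|^2\big\rangle
\leq Cs''|\Psi_k'(s')|\leq C\frac{s''\delta_k}{s'}=C\delta_k^{1/3}.
\]
Here $h_t(y(s',\cdot))\to\kappa(w)$ in measure, by \eqref{inprob}. Since
$s''\to\infty$, the points $y(s'',v)$ have the same limits in $\cL$ as $x_k$,
so $h_t(y(s'',\cdot))\to a$. Thus $a=\kappa(w)$.
\end{proof}

\section{The spectral curve determines the lamination}\label{s:inj}

\subsection{H\"older continuity}

\begin{lemma}\label{holder}
On bounded subsets of $V$ one has
$\|\kappa(w)-\kappa(w')\|\leq C|w-w'|^{1/2}$.
\end{lemma}

\begin{proof}
We may take $w$ and $w'=w+s_0v$ generic, with $|v|=1$. Let
$\langle\cdot\rangle$ now be the mean over $\alpha$ in the compact torus, and
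put $y(s,\alpha)=x(t(w+sv)+i\alpha)$ for $s\in\R$. By \eqref{area}, the
function $\Psi(s)=t^{-2}\langle\psi(y)\rangle$ satisfies
$\Psi''\geq c\langle\|\partial_sh_t(y)\|^2\rangle$ on bounded intervals. It is
convex on $\R$ and locally bounded uniformly in $t$, so its derivative is
locally bounded uniformly in $t$. Hence
\[
\big\langle\|h_t(y(0,\alpha))-h_t(y(s_0,\alpha))\|^2\big\rangle
\leq Cs_0\big(\Psi'(s_0)-\Psi'(0)\big)\leq Cs_0 .
\]
Let $t\to\infty$ and use \eqref{generic}.
\end{proof}

\subsection{Averages over the Hitchin fibres}

For a function $u$ on $\cM^\circ$, let $\hat u(a)$ be its mean over $h^{-1}(a)$
for the volume form $\omega_I^d$. The total volume of the fibre is independent
of $a$.

\begin{proposition}\label{ronkin}
If $u$ is smooth and plurisubharmonic for $J$, then $\hat u$ is
plurisubharmonic on $A^\circ$.
\end{proposition}

\begin{proof}
Types refer to $I$. For a local frame $(e_k)$ of $T^{1,0}$ with dual frame
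$(e^k)$, consider on $(p,0)$-forms the operators
\[
\partial=\sum e^k\wedge\nabla_{e_k},\qquad
\partial'=\sum e^k\wedge\nabla_{Je_k}.
\]
They are anticommuting differentials; up to sign, $\partial'$ is the operator
$\partial_J$ of \cite{AV}. For a real function $v$ put $\mathsf
Dv=\partial'\partial v$. If $Y\in T^{1,0}$, then
\[
\mathsf Dv(Y,J\bar Y)=\Hess v(Y,\bar Y)+\Hess v(JY,J\bar Y).
\]
This is a positive multiple of the trace of $\Hess v$ on the quaternionic line
spanned by $\mathrm{Re}\,Y$. That line is the sum of two $J$-complex lines, so
$\mathsf Du(Y,J\bar Y)\geq0$.

Choose linear coordinates $a_1,\dots,a_d$ on $A$, and regard functions on $A$
as functions on $\cM^\circ$. Let $Y_j$ be the lift of $\partial/\partial a_j$
orthogonal to the fibres. Since the fibres are Lagrangian, the $J\bar Y_j$ are
tangent to them. The frame dual to $(Y_j,J\bar Y_j)$ is $(da_j,\beta_j)$, where
$\beta_j=-d\bar a_j\circ J$. For a function $\chi$ on $A^\circ$ one has
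$\mathsf D\chi=\sum\chi_{j\bar k}\,da_j\wedge\beta_k$. In particular the form
\[
\Xi=\bigwedge_{j=2}^dda_j\wedge\beta_j=\bigwedge_{j=2}^d\mathsf D|a_j|^2
\]
is closed under $\partial$ and $\partial'$.

The tensors $\Omega$ and $J$ are parallel. So for any $(N-1,0)$-form $\eta$, the
functions $\partial\eta/\Omega^d$ and $\partial'\eta/\Omega^d$ are divergences.
Two integrations by parts give, for $\chi\in C_c^\infty(A^\circ)$,
\begin{equation}\label{parts}
\int\chi\,\frac{\mathsf Du\wedge\Xi}{\Omega^d}\,d\mu
=\int u\,\frac{\mathsf D\chi\wedge\Xi}{\Omega^d}\,d\mu .
\end{equation}
Now $\Omega(J\bar Y_j,J\bar Y_k)=0$ and $\Omega(Y_j,J\bar Y_k)=2g(Y_j,\bar
Y_k)$. Evaluating on our frame, we find for every $v$
\[
\frac{\mathsf Dv\wedge\Xi}{\Omega^d}
=c_d\,\frac{\mathsf Dv(Y_1,J\bar Y_1)}{\det g(Y_j,\bar Y_k)},
\]
where $c_d\neq0$ is a constant. Up to a constant, $1/\det g(Y_j,\bar Y_k)$ is
the Jacobian of $h$ in the coarea formula. So \eqref{parts} says that
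$\partial^2\hat u/\partial a_1\partial\bar a_1$ is the fibre mean of
$\mathsf Du(Y_1,J\bar Y_1)\geq0$. The coordinates were arbitrary.
\end{proof}

Fix a nonzero $f\in\cO(M)$, and put
\[
u=\tfrac12\log(1+|f|^2),\qquad u_t=t^{-1}u\circ S_t .
\]
By Lemma \ref{first}, $0\leq u_t\leq C_b$ on $\{R\leq b\}$ for $t\geq1$.

\begin{proposition}\label{limit}
There are a sequence $t_k\to\infty$ and a plurisubharmonic function $F\geq0$ on
$A$ such that $u_{t_k}\to F\circ h$ in $L^1(\{R\leq b\},\mu)$ for every $b$.
\end{proposition}

\begin{proof}
Let $g_t=t^{-2}S_t^*g$. Its volume form is a constant multiple of $\mu$, and
$u_t$ is subharmonic for $g_t$. Let $\chi\in C_c^\infty(A^\circ)$. Lemma
\ref{first} gives $|d\chi|_{g_t}\leq C$ on $\cM$, so by the Caccioppoli
inequality
\[
\int\chi^2|du_t|_{g_t}^2\,d\mu\leq4\int u_t^2|d\chi|_{g_t}^2\,d\mu\leq C.
\]
The potential in the second formula of \eqref{potentials} is $O(t^2)$ on the
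support of $\chi$. Wedge that formula with $\chi^2\omega_I^{N-1}$ and integrate
by parts. Also wedge it with $\omega_I^{d-1}$ and integrate over each fibre.
This gives
\[
\int\chi^2\tr_gg_t\,d\mu\leq C,\qquad
\int\chi^2\tr_g^{\mathrm{vert}}g_t\,d\mu\leq Ct^{-2},
\]
where the second trace is taken along the fibres. By the Cauchy--Schwarz
inequality, $du_t$ is bounded in $L^1_{\mathrm{loc}}(\cM^\circ)$ for the fixed
metric $g$, and its vertical part tends to zero. By Rellich's theorem a
subsequence of $u_t$ converges in $L^1_{\mathrm{loc}}(\cM^\circ)$. The fibres
are connected, so the limit is of the form $F\circ h$. The convergence holds in
$L^1(\{R\leq b\})$, because this set has finite measure and the functions are
uniformly bounded on it.

The function $\hat u$ is bounded on bounded sets. By Proposition \ref{ronkin}
it extends to a plurisubharmonic function on $A$. The Jacobian of $h_t$ is at
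most $Ct^{-N}$ on $\{R\leq bt\}$, and $S_t^*\mu=t^N\mu$. The coarea formula
therefore gives
\[
\int_{|a|\leq b}\big|t^{-1}\hat u(t\cdot a)-F(a)\big|\,d\Leb
\leq C\int_{R\leq b}|u_t-F\circ h|\,d\mu .
\]
So $F$ is an $L^1_{\mathrm{loc}}$ limit of plurisubharmonic functions, and we
take its plurisubharmonic representative.
\end{proof}

\subsection{Proof of the correspondence}

\begin{proposition}\label{factor}
For every $w\in V$ one has $\max(0,\trop f(w))=F(\kappa(w))$.
\end{proposition}

\begin{proof}
Put $a=\kappa(w)$ and $\beta=\max(0,\trop f(w))$, and fix $\delta>0$. Let
$\varrho>0$ be small. By Lemma \ref{holder}, every $w'$ with
$|w'-w|<c\varrho^2$ satisfies $\|\kappa(w')-a\|<\varrho$ and
$|\max(0,\trop f(w'))-\beta|<\delta$. Since $\mu$ is a Haar measure on $T$,
\eqref{generic} and Fatou's lemma give, for large $t$,
\[
\mu\big\{\|h_t-a\|<\varrho,\ |t^{-1}u-\beta|<\delta\big\}
\geq c\,\varrho^{2N}t^N .
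\]
Pull this back by $S_t$ and apply Proposition \ref{limit}. We find that the set
\[
Z_\varrho=\{a'\in A:\|a'-a\|<\varrho,\ |F(a')-\beta|\leq2\delta\}
\]
satisfies $\mu(h^{-1}Z_\varrho)\geq c\varrho^{2N}$. By Lemma \ref{push} there
is an exponent $k$ such that $\Leb(Z_\varrho)\geq c\varrho^k$ for all small
$\varrho$.

In particular $Z_\varrho$ is nonempty, so upper semicontinuity gives
$F(a)\geq\beta-2\delta$. If $F(a)>\beta+2\delta$, then by Lemma \ref{thin} the
measure of $Z_\varrho$ decays faster than every power of $\varrho$, which is
false. Hence $|F(a)-\beta|\leq2\delta$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose that $\kappa(w)=\kappa(w')$. If this point is $0$, then $w=w'=0$ by
\eqref{proper}. Otherwise choose $f_1\in\cO(M)$ with $\trop f_1(w)>0$. Apply
Proposition \ref{factor} to $f_1$ and to $ff_1^k$ with $k$ large. This gives
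$\trop f(w)=\trop f(w')$ for all nonzero $f\in\cO(M)$. Every character of $T$ is
a quotient of two such functions, so $w=w'$.

Now let $a_k\to a$ and $t_k\to\infty$. The points
$w_k=t_k^{-1}\Phi(t_k\cdot a_k)$ are bounded, by \eqref{posproper} and Lemma
\ref{first}. They satisfy $h_{t_k}(x(t_kw_k))=a_k$. By Theorem
\ref{convergence}, each limit point $w$ has $\kappa(w)=a$. So $\kappa$ is
surjective. It is continuous, injective, and proper by \eqref{proper}, hence a
homeomorphism. With $\sigma=\kappa^{-1}$ we have shown that $w_k\to\sigma(a)$.
This is uniform convergence on compact sets.
\end{proof}

\section{Applications}\label{s:appl}

Here $(X,D)$ is again any hyperbolic punctured surface.

\subsection{The Thurston compactification}

Let $\bar A$ be the closed ball obtained from $A$ by adding one point at the
end of each ray $t\cdot a$. Let $\bar V$ be the radial compactification of $V$.
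Changes of triangulation are given by subtraction-free rational functions
\cite{FG}. In logarithmic coordinates they are therefore at bounded distance
from homogeneous piecewise linear homeomorphisms. So $\bar V$ is a
compactification of the component which depends only on the topological
surface. This is the Thurston compactification of Fock and Goncharov.

\begin{corollary}
The parametrization $a\mapsto\rho_a$ extends to a homeomorphism $\bar A\to\bar
V$, given on the boundary by $\sigma$. In particular the compactification
$\bar A$ is independent of the complex structure of $X^*$, and the action of
the mapping class group extends continuously to it.
\end{corollary}

\begin{proof}
Uniformly for $|a|=1$ we have $\Phi(t\cdot a)=t\sigma(a)+o(t)$, and $\sigma$
induces a homeomorphism of the spheres of rays. So the extension is a
continuous bijection between compact Hausdorff spaces.
\end{proof}

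\subsection{The WKB problem for closed loops}

For $\gamma\in\pi_1(X^*)$ let $l_1(a,\gamma)\geq\dots\geq l_n(a,\gamma)$ be the
logarithms of the moduli of the eigenvalues of $\rho_a(\gamma)$, normalized to
have sum zero.

\begin{corollary}
For all $\gamma$ and $i$ the limit
\[
L_i(a,\gamma)=\lim_{t\to\infty}t^{-1}l_i(t\cdot a,\gamma)
\]
exists, locally uniformly in $a\in A$, and is a piecewise linear function of
$\sigma(a)$. The sums $L_1+\dots+L_k$ are continuous plurisubharmonic functions
of $a$. If $a\neq0$, the $L_i(a,\gamma)$ do not all vanish. So every ray
converges in the compactification by projectivized length functions.
\end{corollary}

\begin{proof}
Replacing $\gamma$ by a power, we may pass to the cover of Section
\ref{ss:reduction}. By \cite[Section 9]{FG}, the holonomy of $\gamma$ is
conjugate to a matrix whose minors are Laurent polynomials with nonnegative
coefficients. At positive points its eigenvalues are positive. Let $f$ be the
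$n$-th power of its trace on $\Lambda^k\C^n$, divided by the $k$-th power of
its determinant, which is a monomial. Then $f\in\cO(\Loc)$ has nonnegative
coefficients, and
\[
\log f(\rho_a)=n(l_1+\dots+l_k)+O(1).
\]
By \eqref{nocancel} and Theorem \ref{main}, the limit $L_1+\dots+L_k$ exists
and equals $\frac1n\trop f(\sigma(a))$. It is nonnegative, so it is
plurisubharmonic by Proposition \ref{factor}. Finally, traces generate the
functions on the $\mathrm{SL}_n$ character variety. If all exponents vanished at
$a$, we would have $\trop f_j(\sigma(a))\leq0$ for all the generators in
\eqref{proper}, and hence $a=0$.
\end{proof}

\appendix

\section{Three analytic lemmas}

\subsection{Small values of Laurent polynomials}

\begin{lemma}\label{small}
Let $f$ be a nonzero Laurent polynomial on $T$.
\begin{enumerate}
\item For all $w\in V$ and $s\geq0$, the proportion of the torus $\exp(w+iV)$
on which $\log|f|\leq\trop f(w)-s$ is at most $Ce^{-cs}$.
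\item Let $w_k\to w$, $t_k\to\infty$ and $r_k=e^{-o(t_k)}\leq1$. Then
\[
t_k^{-1}\log|f(\exp(t_kw_k+r_kv))|\to\trop f(w)
\]
in measure, for $v$ in the unit sphere of $V\oplus iV$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $F_w(\zeta)=e^{-\trop f(w)}f(\exp(w+\zeta))$ lie in a fixed
finite-dimensional space $\mathcal E$ of exponential sums, and in a compact
subset of $\mathcal E\setminus\{0\}$. So (1) is the usual sublevel estimate for
trigonometric polynomials of bounded degree whose largest coefficient is
bounded below.

For (2), choose $p$ such that the Taylor polynomial of degree $p$ at $0$
determines an element of $\mathcal E$. The supremum of $|F_{t_kw_k}(r_kv)|$
over $|v|\leq1$ then lies between $cr_k^p$ and $C$, so it is $e^{o(t_k)}$. After
division by this supremum, the functions subconverge uniformly on the closed
unit ball to a nonzero entire function, which is a polynomial if $r_k\to0$. Its
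zero set has measure zero in the sphere.
\end{proof}

\subsection{The image of the volume form}

\begin{lemma}\label{push}
For each $b$ there are $C,\theta>0$ such that
$\mu(h^{-1}Z)\leq C\Leb(Z)^\theta$ for all Borel sets $Z\subset\{|a|\leq b\}$.
\end{lemma}

\begin{proof}
Embed $(\cM^\circ,I)$ as a dense open set in a smooth variety on which $h$
extends to a proper map to $A$. The holomorphic form $\Omega^d$ is locally
square integrable there, so it extends holomorphically. Thus $\mu$ is locally
bounded by a smooth measure. By properness it suffices to work in a small
polydisc. Complete $h$ by $d$ algebraic coordinates to a generically finite map
to $\C^N$, with Jacobian $\Delta$. Then
$\int_{h^{-1}Z}|\Delta|^2\leq C\Leb(Z)$. A small negative power of $|\Delta|$
is integrable, and H\"older's inequality gives the result.
\end{proof}

\subsection{Thinness of sublevel sets}

\begin{lemma}\label{thin}
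Let $F$ be plurisubharmonic near $0\in\C^d$, with $F(0)$ finite, and let
$\delta>0$. For every $k$, as $\varrho\to0$,
\[
\Leb\{\|z\|<\varrho:F(z)\leq F(0)-\delta\}=O(\varrho^k).
\]
\end{lemma}

\begin{proof}
The maximum $m(\varrho)$ of $F$ on the closed ball of radius $\varrho$ is an
increasing convex function of $\log\varrho$, bounded below by $F(0)$. Hence
$\eps=m(5\varrho)-m(\varrho)$ is $o(1/|\log\varrho|)$. If $\eps=0$ then $F$ is
constant near $0$. Otherwise let $z_0$ be a point where $m(\varrho)$ is
attained. The function $v=(F-m(\varrho))/\eps$ vanishes at $z_0$ and is at most
$1$ on the ball of centre $z_0$ and radius $4\varrho$. By \cite[Theorem
4.4.5]{Hor}, the mean of $e^{-v}$ on the concentric ball of radius $2\varrho$ is
bounded by a constant depending only on $d$. That ball contains
$\{\|z\|<\varrho\}$. So the measure in question is at most
$C\varrho^{2d}e^{-\delta/\eps}$.
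\end{proof}

\end{document}
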